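# Computing the Smith form of a matrix polynomial deterministically by augmentation and projection

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Smith form of an $n\times n$ matrix polynomial of degree $d$ can be computed with $\tilde O(n^\omega d)$ field operations by a Las Vegas algorithm. We attain the same bound deterministically, over every field. The matrix is bordered by explicit polynomial columns that complete its rank at all eigenvalues of small multiplicity at once. This gives a projected matrix, smaller by a constant factor, that retains the large invariant factors. The small invariant factors are found modulo a polynomial of low degree. The method also yields an explicit cyclic decomposition of the cokernel, and it extends to singular and rectangular input.

## 1. Introduction

In this paper we study the exact computation of the eigenvalue structure of a matrix polynomial. Let $K$ be a field and $R=K[x]$. A matrix $A$ over $R$ of normal rank $r$ is unimodularly equivalent to $\operatorname{diag}(t_1,\dots,t_r)\oplus 0$, where the $t_j$ are monic and
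$$t_r\mid t_{r-1}\mid\dots\mid t_1 .$$
This is the Smith form of $A$, with the largest invariant factor listed first. It encodes all finite eigenvalues of $A$ and their partial multiplicities.

Storjohann [14] showed in 2003 that the Smith form of a nonsingular $n\times n$ matrix of degree $d$ can be computed by a Las Vegas algorithm with $\tilde O(n^\omega d)$ operations. Up to logarithmic factors, this is the cost of multiplying two such matrices. Deterministic algorithms of the same cost have since been found for linear systems and row reduction [5], kernel and column bases [17, 16], and the determinant and Hermite form [8]. To our knowledge, it has remained open whether the Smith form admits one. We show that it does.

For a square matrix $A$, let
$$D(A)=\max_{\pi}\sum_i\deg a_{i,\pi(i)}$$
be the generic determinant bound, where $\pi$ runs over all permutations. Here and in all degree bounds, the zero polynomial has degree $0$. Thus $\deg\det A\le D(A)\le n\deg A$.

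**Theorem 1.1.** *There are deterministic algorithms, valid over every field $K$, for the following tasks.*

1. *Given a nonsingular $A\in R^{n\times n}$, compute its Smith form $S$ with $\tilde O(n^\omega+n^{\omega-1}D(A))$ operations. Within the same bound, compute $B,F\in R^{n\times n}$ that induce mutually inverse isomorphisms*
$$B:R^n/SR^n\to R^n/AR^n,\qquad F:R^n/AR^n\to R^n/SR^n .$$
2. *Given $A\in R^{m\times n}$ of any rank, with $m\le n$ and degree at most $d\ge1$, compute its Smith form with $\tilde O(m^{\omega-1}nd)$ operations.*

Our starting point is an idea of Hochstenbach, Mehl, and Plestenjak [6]. They make a singular pencil regular either by adding a border whose width is the rank deficiency or by projecting it to its normal rank. The true eigenvalues survive both operations, and the projection preserves their Jordan structure. We apply this idea at the eigenvalues of a *nonsingular* matrix $A$. At each eigenvalue $A$ loses rank. If a border $U$ restores that rank, then the local structure of $A$ is inherited by a square matrix whose size is the width of $U$.

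The borders in [6] are random, and three difficulties arise when they have to be constructed.

- A border cannot be fixed in advance. For every constant $U$ with fewer than $n$ columns, there is an $A$ with a simple eigenvalue at which $[A\ \ U]$ is rank deficient.
- The eigenvalues are not available individually, because we cannot factor polynomials. Treating them together, modulo $\det A$, costs an extra factor $n$.
- No narrow border completes the rank at an eigenvalue of large geometric multiplicity.

We overcome the first two with a polynomial border whose $l$th column has degree at most $(\deg\det A)/l$. For the third we use that eigenvalues of large multiplicity are few.

Section 2 reviews earlier methods and Section 3 collects the tools. The projection theorem is stated in Section 4, and its proof is deferred to Section 9. Section 5 presents the algorithms, and Section 6 recovers $B$ and $F$. An example follows in Section 7. Section 8 treats deficient normal rank, and Section 10 concludes.

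Throughout, we count arithmetic operations and zero tests in $K$. The number $\omega\in[2,3]$ is any exponent for which $n\times n$ matrices can be multiplied with $O(n^\omega)$ operations. The notation $\tilde O$ hides powers of logarithms of dimensions and degrees.

## 2. Review of methods for the Smith form

Random preconditioning for the Smith form goes back to Kaltofen, Krishnamoorthy, and Saunders [7]. Villard [15] gave a deterministic counterpart that runs in polynomial time. Eberly, Giesbrecht, and Villard [3] isolate individual invariant factors of an integer matrix by random perturbations of low rank.

The fastest methods, [14] for polynomials and [2] for integers, use random projections of the inverse. They balance dimension against precision, using that the $j$th largest invariant factor has at most a fraction $1/j$ of the size of the determinant. We use the same balance. What is new is the explicit construction of the projections.

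Table 1 lists the best bounds known to us. The closest deterministic result is that of Zhou, Labahn, and Storjohann [18], which reaches the target cost for the single invariant factor $t_1$.

**Table 1.** Cost for a nonsingular $n\times n$ matrix of degree $d$.

| Method | Output | Operations | Type |
|---|---|---|---|
| Elimination modulo the determinant [12] | all $t_j$ | $\tilde O(n^{\omega+1}d)$ | deterministic |
| Frobenius form [13] of a linearization | all $t_j$ | $\tilde O(n^\omega d^\omega)$ | deterministic |
| High-order lifting [14] | all $t_j$ | $\tilde O(n^\omega d)$ | Las Vegas |
| Kernel bases [18] | $t_1$ | $\tilde O(n^\omega d)$ | deterministic |
| Theorem 1.1 | all $t_j$, $B$, $F$ | $\tilde O(n^\omega d)$ | deterministic |

## 3. Preliminaries

A *prime* $p$ is a monic irreducible polynomial, and $v_p$ is the associated valuation. Primes occur only in proofs. Products, quotients, extended gcds, and Chinese remaindering for polynomials of degree $e$ cost $\tilde O(e)$ operations [4].

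Let $A\in R^{n\times n}$ be nonsingular. Its cokernel
$$M=\operatorname{coker}A=R^n/AR^n\cong\bigoplus_{j=1}^n R/(t_j)$$
has dimension $\deg\det A$ over $K$. The product $t_{k+1}\cdots t_n$ is the gcd of the minors of $A$ of order $n-k$.

We write $\langle U\rangle$ for the submodule of $M$ generated by the columns of $U$, and $M_p$ for the $p$-primary component of $M$. Nakayama's lemma gives
$$\operatorname{rank}\big([A\ \ U]\bmod p\big)=n\quad\Longrightarrow\quad\langle U\rangle_p=M_p. \tag{3.1}$$

The *Hermite form* of $A$ is the unique lower triangular $H$ with $HR^n=AR^n$ whose diagonal entries $h_i$ are monic and whose other entries in row $i$ are reduced modulo $h_i$. Its row degrees sum to $\deg\det A$. For any matrix $X$ with $n$ rows, there is a unique matrix $\operatorname{rem}(X,H)$ whose columns are congruent to those of $X$ modulo $HR^n$ and whose $i$th row is reduced modulo $h_i$ for every $i$.

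The definition of $D$ shows that, for a square matrix $N$ and nonnegative numbers $a_i,b_j$,
$$\deg N_{ij}\le a_i+b_j\ \text{ for all }i,j\quad\Longrightarrow\quad D(N)\le\sum_i a_i+\sum_j b_j. \tag{3.2}$$

We use three published results. All three are deterministic and hold over every field.

**Theorem 3.1** (Labahn, Neiger, and Zhou [8]). *The Hermite form of a nonsingular $A\in R^{n\times n}$ can be computed with $\tilde O(n^\omega+n^{\omega-1}D(A))$ operations.*

**Theorem 3.2** (Storjohann [12, Ch. 7]). *Let $f$ be monic of positive degree, and let $H$ be an $n\times n$ matrix over $R/(f)$. Invertible matrices $P,Z$ over $R/(f)$ such that $PHZ$ is in Smith form can be computed with $\tilde O(n^\omega\deg f)$ operations.*

The bound in [12] is $\tilde O(n^\omega)$ basic operations in a principal ideal ring. In $R/(f)$, each of these reduces to polynomial arithmetic and gcds. Applying Theorem 3.2 once more, to $P$, yields $W=P^{-1}$. Hence, if $H$ is a polynomial matrix with invariant factors $t_j$, we obtain $W$ and $Z$, reduced and invertible modulo $f$, with
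$$HZ\equiv W\operatorname{diag}(s_1,\dots,s_n)\pmod f,\qquad s_j=\gcd(t_j,f). \tag{3.3}$$
For $f=1$ we put $W=Z=0$ and $s_j=1$.

**Theorem 3.3** (Zhou and Labahn [16], see also [10]; Zhou, Labahn, and Storjohann [17]). *Let $A\in R^{m\times n}$, $m\le n$, have degree at most $d\ge1$. A basis of $AR^n$ of degree at most $d$ can be computed with $\tilde O(m^{\omega-1}nd)$ operations. A minimal basis of the right kernel of $A$ can be computed with $\tilde O(n^\omega d)$ operations.*

## 4. Projections of nonsingular matrix polynomials

In this section $H\in R^{n\times n}$ is in Hermite form, with diagonal $h_1,\dots,h_n$ and invariant factors $t_1,\dots,t_n$. We put $M=\operatorname{coker}H$ and $\delta=\deg\det H$.

We begin with a standard description of modules of relations (cf. [11]). It explains how an augmented matrix produces a projected one.

**Proposition 4.1.** *Let $U\in R^{n\times m}$, and write the Hermite form of the augmented matrix*
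$$\begin{bmatrix}H&U\\0&I_m\end{bmatrix}\qquad\text{as}\qquad\begin{bmatrix}G&0\\F&Y\end{bmatrix}. \tag{4.1}$$
*Then $Y$ is in Hermite form, and $y\mapsto Uy$ induces an isomorphism $\operatorname{coker}Y\to\langle U\rangle$. If $\langle U\rangle=M$, then $G=I$ and $UFz\equiv z$ modulo $HR^n$ for all $z\in R^n$.*

*Proof.* The columns of either matrix generate the module of all pairs $(Hw+Uy,\,y)$. Since $G$ is nonsingular, the pairs with first component zero are generated by the last $m$ columns of the Hermite form. Therefore
$$YR^m=\{y: Uy\in HR^n\},$$
which gives the isomorphism. A trailing diagonal block of a Hermite form is again in Hermite form.

The first components show that $GR^n=HR^n+UR^m$. If $\langle U\rangle=M$, then $G$ is unimodular, and so $G=I$. In that case $(z,Fz)$ belongs to the module, which is the last claim. ∎

We call $Y$ the *projection of $H$ along $U$*. By (3.1), it has the same elementary divisors as $H$ at every prime where $U$ completes the rank.

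At a single prime $p$, the rank is completed by the unit vectors $e_j$ with $p\mid h_j$. The following notion combines these choices for all primes.

**Definition 4.2.** A *sorted diagonal* of $H$ is a list of pairs $(g_l,u_l)$, $l=1,\dots,n$, where $g_l$ is monic and $u_l\in R^n$ is reduced modulo $g_l$, such that:

- (a) for every prime $p$ there is a permutation $\pi_p$ with
$$v_p(g_l)=v_p(h_{\pi_p(l)})\quad\text{and}\quad u_l\equiv e_{\pi_p(l)}\pmod{p^{v_p(g_l)}}\qquad\text{for all }l;$$
- (b) $g_n\mid g_{n-1}\mid\dots\mid g_1$.

In particular $\prod_l g_l=\det H$, and $\deg g_l\le\delta/l$. The $g_l$ are the invariant factors of $\operatorname{diag}(h_1,\dots,h_n)$. In general they differ from those of $H$, but they are enough to construct the border.

**Theorem 4.3.** *Let $(g_l,u_l)$ be a sorted diagonal of $H$, and put*
$$k=\lfloor n/4\rfloor,\qquad g=g_{k+1},\qquad f=g^4 .$$
*Let $W=[w_1\ \dots\ w_n]$ and $Z=[z_1\ \dots\ z_n]$ be as in (3.3), and define*
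$$U=[\,w_1\ \dots\ w_{2k}\ \ fu_1\ \dots\ fu_k\,]\in R^{n\times3k}. \tag{4.2}$$
*Then the following statements hold.*

1. *We have $\deg f\le16\delta/n$, and the column degrees of $U$ sum to at most $13\delta$.*
2. *For $j>2k$, the polynomial $t_j$ divides $g^3$. Hence $t_j=s_j$, and $b_j:=Hz_j/t_j$ is a polynomial vector.*
3. *We have $M=\langle U\rangle\oplus\langle b_{2k+1}\rangle\oplus\dots\oplus\langle b_n\rangle$, with $\langle b_j\rangle\cong R/(t_j)$.*
4. *The projection $Y\in R^{3k\times3k}$ of $H$ along $U$ has invariant factors $t_1,\dots,t_{2k},1,\dots,1$.*

No genericity is assumed, and there is no condition on the field. The proof is given in Section 9.

## 5. Methods for extracting the invariant factors

### 5.1. Constructing the border

We have to sort the valuations $v_p(h_1),\dots,v_p(h_n)$ for all primes $p$ at once. A sorting network is suited to this, because its comparisons do not depend on the data. Batcher's network [1] has $O(\log^2n)$ layers. Each layer consists of disjoint comparators $(i,j)$, $i<j$, that move the larger value to position $i$.

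On polynomials, a comparator forms an lcm and a gcd. We carry the vectors along by the classical splitting of an lcm into coprime factors (see, e.g., [9]).

---

**Algorithm 1: Computing a sorted diagonal.**

**Input:** The diagonal $h_1,\dots,h_n$ of $H$.

**Output:** A sorted diagonal $(g_l,u_l)$, $l=1,\dots,n$.

1. Set $g_l=h_l$ and $u_l=e_l\bmod h_l$ for all $l$.
2. For each comparator $(i,j)$ of the network, in order, perform Steps 3–5.
3. Put $a=g_i$, $b=g_j$, $u=u_i$, $u'=u_j$, and $c=b/\gcd(a,b)$.
4. Compute $a_2=\gcd(a,c^{\deg a})$, $a_1=a/a_2$, $b_1=\gcd(b,c^{\deg b})$, and $b_2=b/b_1$.
5. Set $g_i=a_1b_1$ and $g_j=a_2b_2$. Compute the new vectors, reduced modulo $g_i$ and $g_j$, from
$$u_i\equiv u\ (\mathrm{mod}\ a_1),\qquad u_i\equiv u'\ (\mathrm{mod}\ b_1),$$
$$u_j\equiv u\ (\mathrm{mod}\ a_2),\qquad u_j\equiv u'\ (\mathrm{mod}\ b_2).$$

---

**Lemma 5.1.** *Algorithm 1 is correct and uses $\tilde O(n^2+n\delta)$ operations.*

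*Proof.* A prime $p$ divides $c$ if and only if $v_p(b)>v_p(a)$. For such a prime, the full $p$-parts of $a$ and $b$ go into $a_2$ and $b_1$. For every other prime they go into $a_1$ and $b_2$. Thus $\gcd(a_1,b_1)=\gcd(a_2,b_2)=1$, and the congruences in Step 5 have unique reduced solutions.

At a fixed prime $p$, Step 5 therefore exchanges the two valuations if $v_p(b)>v_p(a)$, and the residues of the two vectors move with them. Otherwise it leaves both in place. So property (a) of Definition 4.2, which holds after Step 1, is preserved. Moreover, the network acts on the valuations at $p$ as an ordinary sorting network. This gives (b).

The powers in Step 4 are computed by repeated squaring modulo $a$ and $b$. A comparator thus costs $\tilde O(n(1+\deg a+\deg b))$ operations. Since $\sum_l\deg g_l=\delta$ at all times, a layer costs $\tilde O(n^2+n\delta)$. ∎

### 5.2. Repeated projection

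Theorem 4.3 leads to the following recursion. For $n\le3$ we have $k=0$, and all invariant factors are found in Step 2.

---

**Algorithm 2: Computing the invariant factors by augmentation and projection.**

**Input:** $H\in R^{n\times n}$ in Hermite form, $n\ge1$.

**Output:** The invariant factors $t_1,\dots,t_n$ of $H$.

1. Compute a sorted diagonal with Algorithm 1. Put $k=\lfloor n/4\rfloor$ and $f=g_{k+1}^4$.
2. Compute $W$, $Z$, and $s_1,\dots,s_n$ as in (3.3). Set $t_j=s_j$ for $j>2k$. If $k=0$, stop.
3. Form the border $U$ in (4.2).
4. Compute the Hermite form (4.1), and extract its trailing block $Y$.
5. Apply Algorithm 2 to $Y$. Its first $2k$ invariant factors are $t_1,\dots,t_{2k}$.

---

**Proposition 5.2.** *Algorithm 2 is correct and uses $\tilde O(n^\omega+n^{\omega-1}\delta)$ operations.*

*Proof.* Correctness follows by induction from items 2 and 4 of Theorem 4.3.

Step 1 is covered by Lemma 5.1. The row degrees of $H$ sum to $\delta$, and $\deg f\le16\delta/n$. So reducing $H$ modulo $f$ costs $\tilde O(n^2+n\delta)$, as does Step 3. By Theorem 3.2, the rest of Step 2 costs $\tilde O(n^{\omega-1}\delta)$.

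The augmented matrix in Step 4 has size at most $2n$. Apply (3.2) with the row degrees of $H$ and the column degrees of $U$. This bounds its generic determinant bound by $14\delta$. By Theorem 3.1, Step 4 costs $\tilde O(n^\omega+n^{\omega-1}\delta)$.

Finally, $Y$ is in Hermite form, has size at most $3n/4$, and satisfies
$$\deg\det Y=\dim_K\langle U\rangle\le\delta.$$
Hence there are $O(\log n)$ levels, each within the stated bound. ∎

The constant $14$ does not accumulate over the levels. The degrees of a Hermite form are controlled by its determinant, whatever the degrees of the border that produced it.

## 6. Recovering the cyclic decomposition

Let $S=\operatorname{diag}(t_1,\dots,t_n)$. We call $B\in R^{n\times n}$ a *cyclic basis* for $H$ if $B=\operatorname{rem}(B,H)$ and $B$ induces an isomorphism $\operatorname{coker}S\to\operatorname{coker}H$. The row degrees of a cyclic basis sum to at most $\delta$.

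To lift a cyclic basis from $Y$ to $H$, we must multiply it by $U$. This product may be too large to write down, but its remainder can be computed directly.

**Lemma 6.1.** *Let $U\in R^{n\times m}$ and $X\in R^{m\times l}$, with $l,m\le n$. Suppose that the column degrees of $U$ and the row degrees of $X$ sum to $O(\delta)$. Then $\operatorname{rem}(UX,H)$ can be computed with $\tilde O(n^\omega+n^{\omega-1}\delta)$ operations.*

*Proof.* Consider the two matrices
$$\begin{bmatrix}I_l&0&0\\X&I_m&0\\0&-U&H\end{bmatrix},\qquad
\begin{bmatrix}I_l&0&0\\0&I_m&0\\\operatorname{rem}(UX,H)&\operatorname{rem}(-U,H)&H\end{bmatrix}.$$
In the first, use the second block column to eliminate $X$, and then reduce with the third block column. The result is the second matrix, which is therefore the Hermite form of the first. By (3.2), the first matrix has generic determinant bound $O(\delta)$. Now apply Theorem 3.1. ∎

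**Proposition 6.2.** *A cyclic basis $B$ for $H$, and a matrix $F$ that induces the inverse isomorphism, can be computed with $\tilde O(n^\omega+n^{\omega-1}\delta)$ operations.*

*Proof.* We extend the recursion of Algorithm 2. Let $X$ consist of the first $2k$ columns of a cyclic basis for $Y$; it is empty if $k=0$. The other $k$ columns of that basis correspond to trivial invariant factors. By Proposition 4.1, the columns of $UX$ decompose $\langle U\rangle$ into cyclic summands with annihilators $t_1,\dots,t_{2k}$. By item 3 of Theorem 4.3,
$$B=\operatorname{rem}\big([\,UX\ \ b_{2k+1}\ \dots\ b_n\,],\,H\big)$$
is a cyclic basis for $H$. Lemma 6.1 computes its first $2k$ columns.

For the remaining columns we need $HZ$. Put $e=1+\lceil\delta/n\rceil$, and expand each row of $H$ in powers of $x^e$. This produces at most $2n$ rows of degree less than $e$. Since $\deg Z=O(e)$, multiplying these rows by $Z$ and reassembling the result costs $\tilde O(n^\omega e)$.

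The row degrees of $HZ$ sum to at most $\delta+n\deg f\le17\delta$. So the exact divisions by $t_j$ cost $\tilde O(n^2+n\delta)$, and Lemma 6.1 with $U=I_n$ gives the remainders of the $b_j$. Summing over the $O(\log n)$ levels proves the bound for $B$.

To obtain $F$, compute (4.1) with $U=B$. The row degrees of this augmented matrix sum to at most $\delta$, so Theorem 3.1 gives the required cost. Since $\langle B\rangle=M$, Proposition 4.1 shows that $BFz\equiv z$ modulo $HR^n$. Thus $F$ induces the inverse of the isomorphism induced by $B$. ∎

*Proof of Theorem 1.1, item 1.* Compute the Hermite form $H$ of $A$ by Theorem 3.1. Then $HR^n=AR^n$ and $\delta\le D(A)$. Apply Propositions 5.2 and 6.2. ∎

The matrix $F$ is the polynomial counterpart of a Smith massager in the sense of [2]. The matrices $B$ and $F$ need not be unimodular.

## 7. An example

**Example 7.1.** Let $\operatorname{char}K\ne2$ and
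$$H=\begin{bmatrix}x&0&0&0\\1&x&0&0\\0&0&x^2-x&0\\0&0&0&x^2+x\end{bmatrix}.$$
Algorithm 1 gives $g_1=x^3-x$ and $g_2=g_3=g_4=x$. The vector $u_1$ is congruent to $e_3$ modulo $x-1$ and to $e_4$ modulo $x+1$. So one column completes the rank at both eigenvalues $\pm1$.

Here $k=1$ and $f=x^4$. In (3.3) we find $(s_1,s_2,s_3,s_4)=(x^2,x,x,1)$, and we may take $W=[\,e_1\ \ e_3\ \ e_4\ \ xe_1+e_2\,]$. Hence $t_3=x$, $t_4=1$, and $U=[\,e_1\ \ e_3\ \ x^4u_1\,]$.

A vector $y\in R^3$ satisfies $Uy\in HR^4$ exactly when
$$x^2\mid y_1,\qquad x\mid y_2,\qquad y_2(1)+y_3(1)=0,\qquad y_3(-1)=0 .$$
The projection is therefore
$$Y=\begin{bmatrix}x^2&0&0\\0&x&0\\0&-\tfrac12(x+1)&x^2-1\end{bmatrix}.$$
Its invariant factors $x^4-x^2$, $x$, $1$ are found in Step 2 of the next call. Thus the Smith form of $H$ is $\operatorname{diag}(x^4-x^2,\,x,\,x,\,1)$, which differs from $\operatorname{diag}(g_1,\dots,g_4)$.

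## 8. Normal rank

A singular or rectangular matrix is first compressed to its normal rank, as in [6]. In exact arithmetic, module bases can take the place of the random subspaces used there, and no spurious eigenvalues appear.

*Proof of Theorem 1.1, item 2.* By Theorem 3.3, compute a basis $C\in R^{m\times r}$ of $AR^n$ of degree at most $d$. This also determines the normal rank $r$. The case $r=0$ is trivial, so let $r\ge1$.

Write $A=CE$. The map $E:R^n\to R^r$ is surjective and therefore splits. So $A$ is unimodularly equivalent to $[C\ \ 0]$.

Apply the same step to $C^\top$. We obtain a nonsingular $T\in R^{r\times r}$ of degree at most $d$ such that $A$ is unimodularly equivalent to $T\oplus0$. Since $D(T)\le rd$, item 1 gives the Smith form of $T$ with $\tilde O(r^\omega d)$ further operations. ∎

**Corollary 8.1.** *Let $A$ have at most $n$ rows and columns, and regard it as a polynomial of grade $d\ge1$. Its invariant factors, its partial multiplicities at infinity, and its left and right minimal indices can be computed deterministically with $\tilde O(n^\omega d)$ operations.*

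*Proof.* Pad $A$ with zeros to size $n\times n$. This only adds a known number of minimal indices equal to zero. Apply Theorem 1.1 to $A$ and to $x^dA(1/x)$. The valuations at $x$ of the invariant factors of the latter are the partial multiplicities at infinity. The minimal indices are the column degrees of minimal kernel bases of $A$ and $A^\top$, which Theorem 3.3 provides. ∎

## 9. Proof of Theorem 4.3

We first show that the sorted diagonal controls the small invariant factors.

**Lemma 9.1.** *For $0\le k<n$, the product $t_{k+1}\cdots t_n$ divides $g_{k+1}\cdots g_n$.*

*Proof.* The first product divides every minor of $H$ of order $n-k$. Fix a prime $p$, and take the principal minor with indices $\pi_p(k+1),\dots,\pi_p(n)$. Since $H$ is triangular, this minor is the product of the corresponding diagonal entries. Its valuation at $p$ is $\sum_{l>k}v_p(g_l)$. ∎

*Proof of Theorem 4.3.*

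**Item 1.** Since $k+1>n/4$, we have $\deg g\le\delta/(k+1)\le4\delta/n$. This gives the bound for $\deg f$. The column degrees of $U$ sum to at most
$$3k\deg f+\sum_{l\le k}\deg g_l\le12\delta+\delta .$$

**Item 2.** We have $2k+1\le n$ and $n-k\le3(k+1)$. For every prime $p$, Lemma 9.1 and the two divisibility chains give
$$(k+1)\,v_p(t_{2k+1})\le\sum_{j>k}v_p(t_j)\le\sum_{l>k}v_p(g_l)\le3(k+1)\,v_p(g).$$
Thus $t_j\mid g^3$ for $j>2k$, and $s_j=\gcd(t_j,g^4)=t_j$.

By (3.3), $Hz_j=t_jw_j+fy_j$ for some $y_j\in R^n$. Hence $b_j=w_j+(f/t_j)y_j$ is polynomial. Since $g$ divides $f/t_j$, we also obtain
$$b_j\equiv w_j\pmod g,\qquad t_jb_j\in HR^n\qquad(j>2k). \tag{9.1}$$

**Item 3.** By (9.1) there is a well-defined homomorphism
$$\varphi:L:=\bigoplus_{j>2k}R/(t_j)\to M$$
that sends the generator with index $j$ to $b_j$. We must show that $\varphi$ is injective and that $M=\langle U\rangle\oplus\varphi(L)$. It suffices to check this on each primary component.

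*Case 1: $p\nmid g$.* By item 2, $L_p=0$. So we must show that $\langle U\rangle_p=M_p$.

Let $J=\{j:p\mid h_j\}$. Since $p\nmid g_{k+1}$, Definition 4.2 shows that $|J|\le k$. It also shows that each $e_j$ with $j\in J$ is congruent modulo $p$ to one of $u_1,\dots,u_k$. As $f$ is invertible modulo $p$, these $e_j$ lie in the column space of $U\bmod p$.

Replace column $j$ of $H$ by $e_j$ for every $j\in J$. The resulting matrix is lower triangular, and its diagonal entries are nonzero modulo $p$. Therefore $[H\ \ U]$ has rank $n$ modulo $p$, and (3.1) gives $\langle U\rangle_p=M_p$.

*Case 2: $p\mid g$.* Put $N=\langle w_1,\dots,w_{2k}\rangle_p$. By (9.1), the matrix
$$[\,w_1\ \dots\ w_{2k}\ \ b_{2k+1}\ \dots\ b_n\,]$$
is congruent to $W$ modulo $p$, and so it is invertible modulo $p$. By (3.1),
$$M_p=N+\varphi(L_p). \tag{9.2}$$
Since $f$ annihilates $L$, it follows that $fM_p=fN\subseteq N$. In particular, the columns $fu_l$ of $U$ contribute nothing new at $p$, and $\langle U\rangle_p=N$.

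By (3.3), $M/fM$ is the direct sum of the cyclic modules generated by $w_1,\dots,w_n$, with annihilators $s_1,\dots,s_n$. Using $fM_p\subseteq N$ and item 2, we get
$$M_p/N\cong\bigoplus_{j>2k}\big(R/(s_j)\big)_p=L_p .$$
By (9.2), the map $L_p\to M_p/N$ induced by $\varphi$ is surjective. Its source and target have the same finite dimension over $K$, so it is bijective. Hence $\varphi$ is injective on $L_p$, and the sum in (9.2) is direct.

**Item 4.** By item 3, the elementary divisors of $M$ are those of $\langle U\rangle$ together with those of $L$. Their uniqueness gives
$$\langle U\rangle\cong\bigoplus_{j\le2k}R/(t_j).$$
By Proposition 4.1, this module is isomorphic to $\operatorname{coker}Y$. As $Y$ has size $3k$, its invariant factors are $t_1,\dots,t_{2k}$, followed by $k$ ones. ∎

## 10. Conclusions

The Smith form of a matrix polynomial can be computed deterministically, over every field, at the cost of polynomial matrix multiplication up to logarithmic factors. The algorithm needs $O(\log n)$ Hermite forms of augmented matrices, $O(\log n)$ Smith forms with moduli of low degree, and polynomial gcds. It uses no factorization and no field extension.

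The result counts exact field operations. It does not address rounding errors, or coefficient growth over $\mathbb Q$. We compute the isomorphisms $B$ and $F$, but we do not obtain unimodular multipliers within the same bound. Items 2–4 of Theorem 4.3 hold over $\mathbb Z$ with the same proof, but an integer version of Theorem 1.1 by this route would need a deterministic integer analogue of Theorem 3.1, which we do not have.
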